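# Analytic gradient flows do not oscillate, and deep linear networks almost surely reach a global minimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that gradient flow for a deep linear network with square loss converges to a global minimum from almost every initialization, for all depths, widths and data. This settles the overfitting conjecture of Chitour, Liao and Couillet. The proof rests on two general theorems about real analytic gradient flows. One extends strict saddle avoidance to degenerate saddles. The other is the finiteness conjecture of Kurdyka and Moussu, which we prove with a uniform bound.

## 1. Results and previous work

Armenta, Brüstle, Hassoun and Reineke [1] show that the output of a network factors through a moduli space of double framed quiver representations. For the chain quiver with widths $d_0,\dots,d_N$, a representation is a tuple of matrices $W=(W_1,\dots,W_N)$. The quotient map is $\Phi(W)=W_N\cdots W_1$, and the moduli space consists of the matrices of rank at most $\min d_j$.

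Training takes place in the representation space:
$$\dot W=-\nabla L(W),\qquad L(W)=\tfrac12|\Phi(W)X-Y|^2 ,$$
where $X,Y$ are data matrices and $|\cdot|$ is the Frobenius norm. Does it find the best point of the moduli space?

**Theorem A.** *For every depth, all widths and all data, the flow converges to a global minimizer of $L$ from Lebesgue almost every initial point. The convergence is exponential, with constants depending on the initial point.*

Chitour, Liao and Couillet [2] conjectured this convergence for almost all data and proved it for $N=2$ under assumptions on the widths. Bah, Rauhut, Terstiege and Westdickenberg [3] removed those assumptions. For general $N$, they proved that the limit is almost surely optimal among matrices of its own rank, and conjectured that this rank is maximal.

Other results need special initializations or wide layers [4, 5], balanced initializations and a layer of width one [6, 7], or two layers [8]. The obstacle is that for $N\ge3$ there are large families of saddles with positive semidefinite Hessian [9, 10].

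The usual saddle avoidance theorems [3, 11, 12] require a negative Hessian eigenvalue at the limit. We show that a negative eigenvalue of size $1/t$ along the trajectory is enough.

**Theorem B.** *Let $f$ be real analytic on $\mathbb R^n$. For almost every initial point whose forward trajectory under $\dot x=-\nabla f(x)$ is bounded,*
$$\liminf_{t\to\infty}\ t\,\lambda_{\min}\big(\nabla^2f(x(t))\big)\ge0 .$$

To prove this, one must exclude endless rotation of the Hessian eigenspaces. This follows from our third result.

**Theorem C.** *Let $f$ be real analytic near a compact set $K\subset\mathbb R^n$, and let $A\subset\mathbb R^n$ be subanalytic. For gradient trajectories $x:I\to K$, with $I$ any interval, the number of connected components of $\{t:x(t)\in A\}$ is finite and bounded independently of the trajectory.*

Finiteness for a single trajectory is the *finiteness conjecture for the gradient* of Kurdyka and Moussu [13, §2]. It strengthens Thom's conjecture on limits of secants, proved by Kurdyka, Mostowski and Parusiński [13]. To our knowledge, it was known only in the plane, on isolated surface singularities [14], and in special cases in dimension three [15, 16]. It implies that the unit tangents of a convergent trajectory have a limit, which is another question stated in [13].

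We prove the theorems in the order C, B, A. The use of bounded control functions in Section 3 goes back to Łojasiewicz and to [13, 17].

## 2. Definable preliminaries

"Definable" means globally subanalytic. We freely use cell decomposition, definable choice and monotonicity, all of which hold with parameters [18]. After a semialgebraic cutoff, we may assume in Theorems B and C that $f:\mathbb R^n\to\mathbb R$ is definable and $C^2$, and that $A$ is definable.

We use four further published facts.

**(F1) Preparation** [19]. For definable $F(y,a)$ with $a\in\mathbb R$, there is a cell decomposition such that, on each cell whose $a$-fibres are open intervals,
$$F=m_0\,U(m_1,\dots,m_l),\qquad m_i=A_i(y)\,|a-\xi(y)|^{q_i}.$$
Here $A_i,\xi$ are definable, $q_i\in\mathbb Q$, and $a\ne\xi(y)$ on the cell. The tuple $(m_1,\dots,m_l)$ is bounded, and $U$ is analytic and nowhere zero near the closure of its range.

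**(F2) Types.** A *type* is an ultrafilter of definable subsets of $\mathbb R^n$. Along a type, each definable function has a limit in $[-\infty,\infty]$, and this limit depends definably on parameters [20]. Write $F\asymp G$ if $F/G$ has a finite nonzero limit. Positive definable functions modulo $\asymp$ form a finite-dimensional $\mathbb Q$-vector space under multiplication [21].

**(F3) Length** [17]. Gradient trajectories of $f$ in a compact set have uniformly bounded length.

**(F4) Quasi-convexity** [22]. A definable family of subsets of $\mathbb R^m$ is a finite union of definable families with the following property. Any two points of a fibre are joined within it by a piecewise $C^1$ path of length at most $C(m)$ times their distance.

**Lemma 1.** *Fix a type in the variable $p$ and a definable function $F(\alpha,p)$. As $\alpha$ ranges over $\mathbb R^d$, the nonzero germs $|F(\alpha,\cdot)|$ fall into finitely many $\asymp$-classes.*

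*Proof.* Induct on $d$, writing $\alpha=(\alpha',\alpha_d)$ and preparing $F$ in $\alpha_d$. On a cell that is a graph, $F$ is a function of $(\alpha',p)$. On the other cells, $|F|\asymp|A_0||\alpha_d-\xi|^{q_0}$.

Let $\xi_0(\alpha')$ be the limit of $\xi$. Then $|\alpha_d-\xi|$ is comparable to one of $1$, $|\xi|$ and $|\xi-\xi_0|$. These are definable functions of $(\alpha',p)$, so induction applies. ∎

Put $d_Z=\min(1,\operatorname{dist}(\cdot,Z))$, with $d_\emptyset=1$. A *sheet* of dimension $k<n$ is, in some orthonormal coordinates, the graph of a bounded definable $C^3$ map with bounded derivative on a bounded open subset of $\mathbb R^k$. A bounded definable set of dimension $k$ is covered by finitely many sheets and a closed definable set of smaller dimension. To see this, partition it according to the position of its tangent spaces and apply cell decomposition.

Fix a sheet $V$ and put $B=V\times(0,1)$, with points $b=(p,a)$ and the product metric. A *scale datum* $\mathcal S$ consists of:

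- a closed definable set $\Sigma\supset\overline V\setminus V$ of dimension less than $k$;
- finitely many positive continuous definable functions $\theta_j$ on $V\setminus\Sigma$.

It defines the open sets
$$\Omega=\Omega(\mathcal S,\varepsilon)=\{(p,a)\in B:\ a<\varepsilon d_\Sigma(p),\ \ a/\theta_j(p)\notin[\varepsilon,1/\varepsilon]\text{ for all }j\}.$$

**Lemma 2.** *For definable $F:B\to\mathbb R$ there are $\mathcal S$ and $C$ such that, for small $\varepsilon$:*

1. *On $\Omega$, the function $F$ is $C^1$, has locally constant sign, and satisfies $a|\nabla F|\le C|F|$.*
2. *If $F$ is bounded, then $\sup_\Omega a|\nabla F|\to0$ as $\varepsilon\to0$.*
3. *If $F$ depends only on $p$, then $|\nabla F|\le C|F|/d_\Sigma$ on $V\setminus\Sigma$.*

*Proof.* For part 3, prepare $F$ in each graph coordinate $u_i$. This gives $|\partial_iF|\le C|F|/|u_i-\xi|$. Put all cell boundaries into $\Sigma$.

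In general, prepare $F$ in $a$. As functions $\theta_j$, take the cell boundaries, $|\xi|$, and $|A_i|^{-1/q_i}$ for $q_i\neq0$, using the value $1$ wherever these vanish or are undefined. Choose $\Sigma$ so that, off $\Sigma$, all these functions and the $A_i$ are $C^1$, have locally constant sign, and satisfy part 3.

On $\Omega$ we then have $a|\nabla_pm_i|\le C\varepsilon|m_i|$. If $q_i=0$ or $a<\varepsilon|\xi|$, the same bound holds for $a|\partial_am_i|$. Otherwise $a|\partial_am_i|\le C|m_i|$, and $|m_i|$ is comparable to $|A_i|a^{q_i}$. This quantity is below $\varepsilon^{|q_i|}$ or above $\varepsilon^{-|q_i|}$, so it is small if $m_i$ is bounded. Parts 1 and 2 follow. ∎

Applied to an indicator function, Lemma 2 shows that a given definable set meets a suitable $\Omega$ in an open and closed subset.

**Lemma 3.** *Let $D\subset\mathbb R^l$ be open and definable, and let $Z\subset D\times[-R,R]^m$ be definable. There is a bounded definable vector-valued map $h$ on $D$ with the following property. For $b$ outside a nowhere dense definable set, every $(b,z)\in Z$ and every $u\in\mathbb R^l$, some $C^1$ curve in $Z$ passes through $(b,z)$ with velocity $(u,z')$, where $|z'|\le|dh(u)|$.*

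*Proof.* We may assume that $Z$ is a $C^1$ cell over an open cell. Let $L_{b,z}u$ be the shortest $z'$ such that $(u,z')$ is tangent to $Z$. It is linear in $u$, and every section $\sigma$ satisfies $|L_{b,\sigma(b)}u|\le|d\sigma(u)|$ wherever it is differentiable.

For generic $b$ we have $\sup_z\|L_{b,z}\|<\infty$. Otherwise $\sup_z|L_{b,z}e_i|=\infty$ on a box, for some $i$. Definable choice would then give a section with $|\partial_i\sigma|\ge1/(b_i-\beta)$ generically, where $\beta$ is the left endpoint of the box. But bounded definable curves have finite length.

Consider all rows of the matrices $L_{b,z}$ as $z$ varies. Definably choose among them a basis of their span whose volume is at least half the supremum. By Cramer's rule, every row is a combination of these with coefficients at most $2$ in absolute value. The chosen rows come from sections $\sigma_1,\dots,\sigma_r$ with $r\le l$. Take $h$ to be a large constant multiple of $(\sigma_1,\dots,\sigma_r)$. ∎

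## 3. Finite length in a tube

Let $V$ be a sheet and $\Pi(p)$ the orthogonal projection onto $T_pV$. Let $a_0$ be a positive definable function on $V$. Where $a_0$ is $C^3$, set
$$\omega=\nabla\log a_0,\qquad g=a\,\omega(p),\qquad \kappa=\tfrac12(|\zeta|^2-1)\quad(\zeta\in\mathbb R^n).$$
We describe points near $V$ by
$$x=p+a\zeta,\qquad |\zeta|\le1,\qquad \Pi\zeta+\kappa g=0. \tag{1}$$
The fibres are spherical caps, bent so that the motion along them is still a gradient flow of $f$.

A *tube curve* is a locally Lipschitz curve $(p,a,\zeta)$ satisfying (1) and $\dot x=-\nabla f(x)$, such that $\dot a=\langle g,\dot p\rangle$ at almost every time with $|\zeta|<1$.

**Proposition 4.** *There are $\mathcal S,\varepsilon,C$ such that every tube curve over $\Omega(\mathcal S,\varepsilon)$ satisfies $\int|\dot\zeta|\,dt\le C$. If $\omega$ ranges within a definable family, the functions $\theta_j$ of $\mathcal S$ can be taken from a fixed definable family.*

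*Proof.* We will introduce finitely many definable functions and sets on $B$. Each time, we enlarge $\mathcal S$ and decrease $\varepsilon$ so that Lemma 2 applies to them. A curve in $\Omega$ then stays in one open cell of each decomposition of $B$ that we use, so we argue one cell at a time.

Constants $C$ are independent of the curve and of $\varepsilon$. The symbol $o(1)$ denotes a quantity tending uniformly to zero with $\varepsilon$.

**Step 1: the equations of motion.** We may restrict to $|g|<1/2$. The solutions of (1) form two manifolds, $\mathcal X_1$ where $|\zeta|<1$ and $\mathcal X_2$ where $|\zeta|=1$. Both project submersively to $B$. Let $P$ be the orthogonal projection onto the tangent space of the fibre, and put
$$s=f(x),\qquad v=|P\nabla f(x)|/a .$$
A *jet* is a tangent vector $(\dot b,\dot\zeta)$ to $\mathcal X_i$ with $\dot x=-\nabla f(x)$ and, if $i=1$, with $\dot a=\langle g,\dot p\rangle$. Jets form a definable set, and the velocity of a tube curve is a jet at almost every time.

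For a jet and any tangent vector $(b',\zeta')$ at the same point of $\mathcal X_i$, we claim that
$$\langle\dot p+\dot a\zeta,\ x'\rangle=\langle\dot b,b'\rangle-a\langle p',\dot\Pi\zeta+\kappa\dot g\rangle . \tag{2}$$
On $\mathcal X_2$ we have $\kappa=\langle\zeta,\zeta'\rangle=0$. So in both cases $\langle g,\dot p\rangle$ may be replaced by $\dot a$ when it multiplies $\kappa$ or $\langle\zeta,\zeta'\rangle$. The constraint (1) and its derivative therefore give
$$\langle\dot p+\dot a\zeta,\ p'+a'\zeta\rangle=\langle\dot b,b'\rangle+\kappa\dot a\,(a'-\langle g,p'\rangle),$$
$$\langle\dot p+\dot a\zeta,\ \zeta'\rangle=-\langle\dot p,\Pi'\zeta+\kappa g'\rangle .$$
Symmetry of the second fundamental form of $V$ and of the Hessian of $\log a_0$ gives
$$\langle\dot p,\Pi'\zeta\rangle=\langle p',\dot\Pi\zeta\rangle,\qquad a\langle\dot p,g'\rangle-a\langle p',\dot g\rangle=a'\langle g,\dot p\rangle-\dot a\langle g,p'\rangle .$$
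These identities prove (2). Taking $b'=0$ shows that $aP\dot\zeta=-P\nabla f$.

**Step 2: estimates for all jets.** Let $h_0$ consist of $\Pi$, $g$, and the maps given by Lemma 3 for $\mathcal X_1$ and $\mathcal X_2$. A *gauge* is a bounded definable map $h$ on $B$ that includes the components of $h_0$. We enlarge gauges by appending components, and write $\dot h=dh(\dot b)$.

Two lifts of $\dot b$ differ by a vector tangent to the fibre. Hence
$$|\dot\zeta|\le v+|\dot h_0|. \tag{3}$$
Let $\psi(b,s)$ be bounded, definable and $C^1$ on an open set, with $\psi_s\ge0$. Lemma 3, applied to its graph over $\mathcal X_i$, gives a gauge $h$ and a lift $(\dot b,\zeta')$ for which both $|\zeta'|$ and the derivative of $\psi$ are at most $|\dot h|$. Comparing the jet with this lift gives
$$\dot\psi\le|\dot h|+a^2\psi_s\,v\,(|\dot h|-v). \tag{4}$$

Next, for any definable function $c$ on $B$, all jets over $\Omega$ satisfy
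$$|\dot b+\nabla c|\le Ca\big(v+|\dot h_0|+|s-c|/a^2\big). \tag{5}$$
First consider a definable choice of one jet over each $b$. Then $\zeta$ and $s$ are functions of $b$, and Lemma 2 gives $a|d\zeta|\le1$ and $a|\nabla(s-c)|\le C|s-c|$. For a unit vector $b'$, (2) and (3) give
$$ds(b')=-\langle\dot x,x'\rangle=-\langle\dot b,b'\rangle+O\big(a(v+|\dot h_0|)\big).$$
This proves (5) for the chosen jets.

Now let $R\in[0,\infty]$ be the least constant for which a jet satisfies (5). Choose the jets so that $\min(R,1/a)$ is at least half its supremum over $b$. Then $\min(R,1/a)\le2C$ for every jet. Since $a<\varepsilon$, this proves (5).

For a gauge $h$, put $w=|dh(\nabla c)|$. We have $a|dh|=o(1)$ and $|\dot h_0|\le w+|\dot h+dh(\nabla c)|$. Thus (5) implies
$$|\dot h+dh(\nabla c)|\le o(1)\big(v+w+|s-c|/a^2\big). \tag{6}$$

**Step 3: finitely many levels.** Apply Lemma 3 over $B\times\mathbb R$ to
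$$\{(b,s,\zeta):(b,\zeta)\in\mathcal X_i,\ f(p+a\zeta)=s\},$$
with the vector $\partial_s$. We obtain a bounded definable map $H(b,s)$ with $1\le a^2v|\partial_sH|$ for generic $(b,s)$.

Choose definable levels $c_1(b)<\dots<c_M(b)$ enclosing all values of $s$, so that in each gap this inequality holds and every component of $\partial_sH$ has constant sign and is monotone in $s$. In the $j$th gap, a signed sum $\psi_j$ of the components of $H$ is bounded and satisfies
$$a^2v\,\partial_s\psi_j\ge1. \tag{7}$$
Boundedness and monotonicity give $|\partial_sH|\le C/\min_j|s-c_j|$. Consequently
$$\min_j|s-c_j|\le Ca^2v. \tag{8}$$

**Step 4: reduction to one level.** Put $\Delta_j=c_{j+1}-c_j$ and $\chi_j=(s-c_j)/\Delta_j$. Choose a gauge for which (4) holds for every $\chi_j$ on its gap.

Call the $j$th gap *passable* over $b$ if some jet over $b$ has $\frac13\le\chi_j\le\frac23$ and $\dot\chi_j\ge0$. This condition is definable, so it is constant along our curve.

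For such a jet, (8) gives $\Delta_j\le Ca^2v$. Then (4) gives $v\le C|\dot h|$, and (6) gives $|\dot h|\le2w_j$, where $w_j=|dh(\nabla c_j)|$. Thus a passable gap satisfies
$$\Delta_j\le Ca^2w_j,\qquad w_{j+1}\le w_j+o(1)\Delta_j/a^2\le2w_j ,$$
where the second estimate uses Lemma 2 for $\Delta_j$.

The curve meets the midpoint of a non-passable gap at most once. Cut it at these at most $M$ times, and consider one piece. The level nearest to $s$ always belongs to one fixed run of levels joined by passable gaps. Let $c$ be the lowest level of that run. By (8) and the preceding estimates,
$$|s-c|\le C_1a^2(v+w),\qquad w=|dh(\nabla c)|. \tag{9}$$
This remains true, with the same $C_1$, when $h$ is enlarged. For each larger gauge, (6) becomes
$$|\dot h+dh(\nabla c)|\le o(1)(v+w). \tag{10}$$
Each component of $dh(\nabla c)$ has constant sign along the curve, and $h$ is bounded. Integrating (10) componentwise over any compact time interval therefore gives
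$$\int(w+|\dot h|)\le C+o(1)\int v. \tag{11}$$

**Step 5: control functions.** Choose $h$ so that (4) also holds for every $\psi_j$, and put $D=17C_1a^2w$. The levels $c_j$ and $c\pm D$ cut the range of $s$ into finitely many strips.

In a strip where $|s-c|>D$, (9) gives $v>16w$. Then (10) gives $|\dot h|\le v/4$. By (4) and (7), $\dot\psi_j\le-v/2$ there.

In a strip where $|s-c|<D$, put $\chi=(s-c)/D$. Keeping $D$ fixed, enlarge $h$ to a gauge $\tilde h$ for which (4) holds for $\chi$. Put $\tilde w=|d\tilde h(\nabla c)|$ and $m=D/(a^2\tilde w)\le17C_1$. By (10), $|\dot{\tilde h}|\le2\tilde w+v/2$. Hence
$$\frac{d}{dt}(m\chi)\le|\dot m|+m|\dot{\tilde h}|+2v-\frac{v^2}{2\tilde w}\le|\dot m|+m|\dot{\tilde h}|+\tfrac92\tilde w-v .$$

Enlarge the gauge to include $\tilde h$ and $m$, and again call it $h$. In every strip we now have a bounded definable $\psi$, increasing in $s$, such that along the curve
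$$v\le-2\dot\psi+C(w+|\dot h|). \tag{12}$$
Add the limits $\psi^\pm(b)$ at the two edges of the strip to the gauge. They are continuous on $\Omega$, so by monotonicity $\psi$ extends continuously to the edges.

Integrate (12) over the visits to the strip during a compact time interval. A visit that returns to the same edge changes $\psi$ by at most the variation of $\psi^\pm$ during that visit. Visits that cross the strip are finite in number and alternate in direction. Their contributions cancel in consecutive pairs, up to the variation of $\psi^\pm$. At most three visits remain, and each changes $\psi$ by a bounded amount.

It remains to consider the times spent on an edge $s=\gamma(b)$. At almost every such time, $\dot s=\dot\gamma$. Lemma 3 for the set $\{s=\gamma\}\subset\mathcal X_i$ gives a lift with the same derivative of $s$. Thus $\langle P\nabla f,\dot\zeta-\zeta'\rangle=0$, and $v\le|\dot h|$ after one more enlargement of the gauge.

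Altogether, $\int v\le C+C\int(w+|\dot h|)$. For small $\varepsilon$, this and (11) bound both integrals. Then (3) proves the length bound.

**Step 6: families.** The definable objects in Steps 1–5 were obtained from $\omega$ and the real number $C_1$ by finitely many uses of differentiation, definable choice and cell decomposition. Perform these operations with $C_1$ and the parameters of $\omega$ as additional variables. Then prepare the resulting functions in $a$. The functions $\theta_j$ are read off these preparations as in Lemma 2, so they belong to a fixed definable family. ∎

## 4. Proof of Theorem C

### 4.1. A notion of "eventually"

An *arc* is a trajectory in $K$ defined on an open interval. Suppose that the number $\nu$ of components of $x^{-1}(A)$ is not uniformly bounded over arcs. Call a set of arcs *hereditary* if it is closed under taking subarcs. To *cut* an arc means to delete finitely many times.

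There is an ultrafilter $\mathcal U$ on the set of arcs along which $\nu\to\infty$ and which has the following property.

**(U)** If $\mathcal G$ is hereditary and, for some fixed $J$, $\mathcal U$-almost every arc can be cut into at most $J$ members of $\mathcal G$, then $\mathcal G\in\mathcal U$.

To construct it, consider the conditions "the arc belongs to $\mathcal G$ or cannot be cut into at most $J$ members of $\mathcal G$". Given finitely many of them, start with an arc with very large $\nu$. Whenever a condition fails, cut accordingly and keep the piece with largest $\nu$. By heredity, each condition fails at most once. So these conditions and the conditions $\nu\ge m$ have the finite intersection property, and $\mathcal U$ exists.

In this section, a statement holds *eventually* if it holds at all times on $\mathcal U$-almost every arc. Limits and the symbols $o$, $O$, $\sim$ refer to this filter. By (U), **a bounded function of $x$ that traces continuous curves of uniformly bounded length on almost every arc converges.**

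Call a point $q$, depending on the arc and the time, *tame* if it is eventually inside or eventually outside each definable set. A tame point determines a type, and its definable images are tame. A continuous point of a definable manifold is tame if it eventually avoids each nowhere dense definable subset.

Since $\nu\to\infty$, the point $x$ is not tame. We derive a contradiction.

### 4.2. Induction on dimension

Call a closed definable set $Z$ *resolved* if there is a tame $q$ with $|x-q|=o(d_Z(x))$. This has two consequences.

First, $d_Z(x)>0$ eventually. Indeed, $d_Z(q)$ is eventually positive or eventually zero, and the latter would force $x=q$.

Second, $\min(1,d_{Z'}(x)/d_Z(x))$ converges for every closed definable $Z'$, since $x$ can be replaced by $q$. It follows that finite unions of resolved sets are resolved. So are their closed definable subsets.

We show by induction that every closed definable set of dimension less than $n$ is resolved. Then $x$ eventually avoids each of them and is tame, which is the desired contradiction.

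The empty set is resolved because $x$ converges, by (F3). For the inductive step it suffices to resolve $\overline V$, where $V$ is a sheet of dimension $k$. Put $\rho=d_{\overline V}(x)$. We may assume that
$$\rho=o(d_\Sigma(x))\quad\text{for every closed definable }\Sigma\text{ with }\dim\Sigma<k,$$
since otherwise a point resolving $\Sigma$ also resolves $\overline V$. Call any quantity with this property *negligible*.

Write $V$ as the graph of $G$, and let $u$ be the first $k$ coordinates of $x$. Since $\rho$ is negligible and $DG$ is bounded, $p_0=(u,G(u))$ is eventually defined and $|x-p_0|=O(\rho)$. Thus $p_0$ eventually avoids each $\Sigma$ and is tame.

If $p\in V$ and $|p-p_0|$ is negligible, then $p$ is tame with the same type. By part 3 of Lemma 2, $\theta(p)\sim\theta(p_0)$ for every positive definable $\theta$.

Let $\mathcal L$ be the set of positive definable functions $\theta$ on $V$ for which $\rho/\theta(p_0)$ does not tend to zero. If $a_0\in\mathcal L$ and $\theta\notin\mathcal L$, then $a_0=o(\theta)$, because their ratio has a limit. In particular, members of $\mathcal L$ are negligible.

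### 4.3. Tube coordinates

Take $a_0\in\mathcal L$ and a constant $\Lambda>0$. If $\rho>0$ eventually, we also allow $a_0=1$ and $\Lambda=0$. We solve
$$\Pi(p)(x-p)+\tfrac12\big(|x-p|^2-a^2\big)\omega(p)=0,\qquad a=\max\big(|x-p|,\Lambda a_0(p)\big) \tag{13}$$
for $p\in V$.

Rescale about $p_0$ by the negligible length $r=\rho+\Lambda a_0(p_0)$. By part 3 of Lemma 2, on every fixed ball the rescaled $V$ tends to a plane in $C^2$, the rescaled $\omega$ tends to zero in $C^1$, and the rescaled $\Lambda a_0$ is bounded with gradient tending to zero.

Thus (13) is an $o(1)$ Lipschitz perturbation of the linear equation for orthogonal projection onto a plane. The contraction principle gives a unique solution with $|p-p_0|\le Cr$, for a large fixed $C$. It is locally Lipschitz in $x$, and $|x-p|=\rho+o(r)$.

With $\zeta=(x-p)/a$, we obtain a tube curve with $a\sim\max(\rho,\Lambda a_0)$.

### 4.4. Resolving the sheet

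**Case 1: $\rho>0$ eventually, and $\rho/\theta$ tends to $0$ or $\infty$ for every positive definable $\theta$.** Use $a_0=1$ and $\Lambda=0$. Then $(p,a)$ eventually lies in each $\Omega(\mathcal S,\varepsilon)$, so it is tame by Lemma 2. By Proposition 4, $\zeta$ converges to some $\zeta_\infty$. The tame point $p+a\zeta_\infty$ resolves $\overline V$.

**Case 2: $\mathcal L\neq\emptyset$.** By (F2), there are $m_1,\dots,m_d$ such that every positive definable function is $\asymp\prod m_i^{\alpha_i}$ for some $\alpha\in\mathbb Q^d$. The corresponding fields $\omega=\sum\alpha_i\nabla\log m_i$ lie in one definable family. By Proposition 4 and Lemma 1, all the associated functions $\theta_j$ fall into finitely many $\asymp$-classes.

Choose $a_0=\prod m_i^{\alpha_i}\in\mathcal L$ of order at least that of each of these classes lying in $\mathcal L$. Such choices are cofinal in $\mathcal L$. Let $\mathcal S,\varepsilon$ be given by Proposition 4 for this $a_0$.

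For every sufficiently large $\Lambda$, the curve $(p,a)$ eventually lies in $\Omega(\mathcal S,\varepsilon)$, because:

- $a$ is negligible;
- $a=o(\theta_j)$ if $\theta_j\notin\mathcal L$;
- $a\ge\Lambda a_0>\theta_j/\varepsilon$ if $\theta_j\in\mathcal L$.

Hence $\zeta$ converges. Since $|\zeta|=\min(1,\rho/(\Lambda a_0))+o(1)$ for all large $\Lambda$, the ratio $\rho/a_0$ has a limit in $(0,\infty]$.

If this limit is finite, take $\Lambda$ larger than it. Then $p+\Lambda a_0(p)\zeta_\infty$ resolves $\overline V$. If the limit is infinite for every such $a_0$, we are in Case 1.

**Case 3: $\mathcal L=\emptyset$.** It suffices to show that $\rho>0$ eventually, since Case 1 then applies. Put $y_i=x_{k+i}-G_i(u)$. We have $\dot y_i=F_i(x)$ for continuous definable functions $F_i$.

Suppose that all $F_i(p_0)$ vanish eventually. Then $p_0$ eventually lies in an open part of $V$ to which $\nabla f$ is tangent. By uniqueness of solutions, $\rho$ vanishes everywhere or nowhere on almost every arc. Since $x$ is not tame, $\rho>0$ eventually.

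Otherwise some $F_i(p_0)$ is eventually nonzero. The distance from $p_0$ to $\{F_i=0\}$ is then positive and definable, so it is much larger than $\rho$. Hence $y_i$ is strictly monotone on almost every arc and vanishes at most once. By (U), it is eventually nonzero.

This proves Theorem C. ∎

**Corollary 5.** *Along a bounded forward trajectory, every definable function of $(t,x(t))$ is eventually $C^1$ and monotone as $t\to\infty$. Its derivative is again such a function.*

*Proof.* The curve $(1/t,x(t))$ is a gradient trajectory of $\tau^3/3+f(x)$. By Theorem C, it eventually stays in one cell on which the given function is $C^1$. The derivative along the flow is definable there, so its sign is eventually constant. ∎

## 5. Proof of Theorem B

Fix a compact set $K$. Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $M=-\nabla^2f$, choose a definable orthonormal eigenframe, and put $\lambda_j=|\mu_j|+\mu_1$. By Corollary 5, it suffices to show that the trajectories in $K$ with $\lim t\mu_1>0$ form a null set.

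Along such a trajectory, the eigenframe and the ratios $\mu_j/\lambda_j$ converge. So do the quantities $t\dot\lambda_j/\lambda_j$, and their limits are finite because $c/t\le\lambda_j\le C$. We split these trajectories into countably many measurable classes in three stages. All conditions below are required for $t\ge T$, with $T$ fixed in each class.

**A spectral gap.** Choose a rational $\gamma\in(0,1)$ different from every $\lim\mu_j/\mu_1$, and put $\sigma=\gamma\mu_1$. Within a class we may fix $\gamma$ and $c>0$ such that
$$\sigma\ge c/t,\qquad|\mu_j-\sigma|\ge c\lambda_j .$$
For two trajectories $x,y$ in $K$, write $z=y-x$. Apply Theorem C to $f(x)+f(y)$, with a unit vector $e$ as an additional constant coordinate. It bounds the number of sign changes of $\langle e,\dot z-\sigma(x)z\rangle$ by a constant $J\ge1$. Fix $\varepsilon>0$ small in terms of $n,c,J$.

**An estimate for pairs.** Within a class, fix an orthonormal frame $e_j$ and numbers $\kappa_j$ close to the limits of the eigenframe and of $\mu_j/\lambda_j$. We can arrange that $x(t)$ lies in
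$$X_{j,\lambda}=\{x:\ |\langle e_j,M(x)u-\kappa_j\lambda u\rangle|\le\varepsilon(|M(x)u|+\lambda|u|)\ \text{ for all }u\}$$
whenever $\lambda=\Lambda\lambda_j(x(t))$ and $\Lambda$ is close to $1$.

Apply (F4) to the family $\{(\lambda x,-\nabla f(x)):x\in X_{j,\lambda}\}$, with parameter $\lambda$. Integrating along a path shows that two points in the same piece satisfy
$$|\langle e_j,\dot z-\kappa_j\lambda z\rangle|\le C(n)\,\varepsilon\,(|\dot z|+\lambda|z|).$$

As $\Lambda$ varies, the piece containing $x(t)$ changes at boundedly many values. These values are definable functions of $x(t)$, so they converge. We may therefore fix, within a class, a rational open interval of values $\Lambda$ near $1$ and a piece containing $x(t)$ for all of them.

Consequently there is $\delta>0$ with the following property. If two trajectories of the class satisfy
$$|\log\lambda_j(x)-\log\lambda_j(y)|\le\delta\quad\text{for all }j \tag{14}$$
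at some time, then at that time the coordinates $z_j=\langle e_j,z\rangle$ satisfy
$$|\dot z_j-\mu_j(x)z_j|\le C(n)\,\varepsilon\,(|\dot z|+\lambda_j(x)|z|). \tag{15}$$

**Slow variation.** Finally, fix $\eta>0$ small in terms of $n,c,\delta$. Within a class, we may fix numbers $\beta_j$ such that $\log\lambda_j-\beta_j\log t$ is an $\eta$-Lipschitz function of $\log t$.

We now show that each class is null. Let $E$ be its set of positions at time $T$. Fix a line parallel to $e_1$ and a time $t_1>T$. Suppose that two points of $E$ on this line have trajectories satisfying (14) throughout $[T,t_1]$. Put
$$u(t)=z(t)\exp\Big(-\int_T^t\sigma(x)\Big),\qquad S=\max_{[T,t_1]}|u| .$$
Each $u_j$ has at most $J+1$ intervals of monotonicity, so $\int|\dot u|\le CJS$. By (15),
$$|\dot u_j-(\mu_j-\sigma)u_j|\le C\varepsilon(|\dot u|+\lambda_jS).$$
Whenever $|u_j|>C\varepsilon S/c$, it follows that $\pm\frac d{dt}|u_j|\ge-C\varepsilon|\dot u|$, where the sign is that of $\mu_j-\sigma$.

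Put $\varepsilon'=C\varepsilon(J+1/c)$. If $\mu_j<\sigma$, then $j\ne1$ and $u_j(T)=0$, so $|u_j|\le\varepsilon'S$ throughout. If $\mu_j>\sigma$, then $|u_j|\le|u_j(t_1)|+\varepsilon'S$ throughout. By the choice of $\varepsilon$,
$$|z(T)|\le S\le2|u(t_1)|\le2\operatorname{diam}(K)\,(t_1/T)^{-c}.$$

Sample the functions $\log\lambda_j-\beta_j\log t$ at steps $\delta/(10\eta)$ in $\log t$, and round their values to multiples of $\delta/10$. On $[T,t_1]$ there are $O(t_1^{C(n)\eta/\delta})$ possible records. Two trajectories with the same record satisfy (14).

The intersection of $E$ with the line therefore has measure $O(t_1^{C(n)\eta/\delta-c})$, which tends to zero. By Fubini, $E$ is null. The time-$T$ map is a local diffeomorphism, so the corresponding initial points form a null set. ∎

## 6. Proof of Theorem A

The restriction of $W_1$ to $(\operatorname{im}X)^\perp$ is constant under the flow and does not enter $L$. So we may assume that $XX^{\mathsf T}$ is invertible. Every trajectory is then bounded and converges to a critical point [3]. This uses conservation of the momentum map, which also appears in [1, §7.3].

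Put $\lambda_-=\max(0,-\lambda_{\min}(\nabla^2L))$.

**Lemma 6.** *Near any critical point $W^*$, with $\varrho=|W-W^*|$,*
$$L(W)-L(W^*)\le C|\nabla L|^2+C\varrho^2\big(\lambda_-+|\nabla L|\big). \tag{16}$$
*Moreover, every local minimum of $L$ is global.*

The second assertion is known (see [3, 9] and the references there). We include its short proof.

*Proof.* Both assertions are invariant under linear changes of coordinates. Replacing $W_1$ by $W_1(XX^{\mathsf T})^{1/2}$, changing $Y$ and dropping a constant, we may assume that $L=\frac12|\Phi-Y|^2$. Put $\Phi^*=\Phi(W^*)$ and $r=\operatorname{rank}\Phi^*$.

*A normal form.* The representation $W^*$ is the direct sum of two subrepresentations: the one generated by $(\ker\Phi^*)^\perp$, and the one formed by the preimages of $(\operatorname{im}\Phi^*)^\perp$. By Gabriel's theorem, both are sums of interval representations $\alpha=[s_\alpha,e_\alpha]$. The first consists of $r$ copies of $[0,N]$, and the second contains no such interval. Use the corresponding bases.

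Draw an arrow $\alpha\to\beta$ if $s_\alpha<s_\beta\le e_\alpha+1\le e_\beta$. For each arrow, add a variable $y_{\beta\alpha}$ to the $(\beta,\alpha)$ entry of $W^*_{e_\alpha+1}$. The resulting family $W^*+y$ is transverse to the orbit of $\prod_{j=0}^N\mathrm{GL}(d_j)$.

Indeed, the $(\beta,\alpha)$ entries of a tangent vector $(\xi_jW_j^*-W_j^*\xi_{j-1})_j$ are the successive differences $\xi_j^{\beta\alpha}-\xi_{j-1}^{\beta\alpha}$, where $\xi^{\beta\alpha}_j=0$ for $j\notin\alpha\cap\beta$. These differences are arbitrary unless both end terms are forced to vanish. That happens exactly when $\alpha\to\beta$, and then the only constraint is that their sum is zero.

Thus each nearby point is $W=g\cdot(W^*+y)$ with $|g-1|+|y|=O(\varrho)$. We have
$$\Phi(W)=Z+D,\qquad Z=g_N\Phi^*g_0^{-1},\qquad D=g_NS(y)g_0^{-1}.$$
The entries of $S(y)$ are sums of products of the variables along paths of positive length, from an interval containing $0$ to one containing $N$. The matrix $S(y)$ is normal at $\Phi^*$ to the manifold of rank $r$ matrices.

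Write $D=D_1+D_2$, separating the paths of length one from the longer paths. With $R=\Phi(W)-Y$,
$$L(W)=\tfrac12|Z-Y|^2+\langle R,D_1\rangle+\langle R,D_2\rangle-\tfrac12|D|^2. \tag{17}$$

*Long paths.* Call an interval interior if it contains neither $0$ nor $N$. Multiply the variables from intervals containing $0$ to interior intervals by $1+\tau$. Multiply those from interior intervals to intervals containing $N$ by $1-\tau$. Each long path has exactly one variable of each kind.

This moves $W$ along a straight line with speed $O(\varrho)$ and changes $\Phi$ to $\Phi-\tau^2D_2$. Taking the second derivative of $L$ gives
$$\langle R,D_2\rangle\le C\varrho^2\lambda_- .$$

*Short paths.* The variables in $D_1$ occur in no longer path. Scaling them gives
$$\langle R,D_1\rangle\le C|\nabla L||D_1|\le C|\nabla L|(|D|+\varrho^2).$$

*The rank $r$ part.* A unit tangent vector to the rank $r$ manifold at $Z$ can be written as $T=\xi Z+Z\xi'$, with $\xi,\xi'$ bounded and $\xi D=D\xi'=0$. Varying $g_N$ and $g_0$ shows that $|\langle R,T\rangle|\le C|\nabla L|$. Also $|\langle D,T\rangle|\le C\varrho|D|$. So the norm $\gamma$ of the tangential part of $Z-Y=R-D$ satisfies
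$$\gamma\le C(|\nabla L|+\varrho|D|).$$

Let $Q$ be the orthogonal projection onto $\operatorname{im}Z$. Both $Z-QY$ and $(Z-Y)Z^{\mathsf T}$ are $O(\gamma)$. Hence $(I-Q)YY^{\mathsf T}Q=O(\gamma)$, and $Q$ is within $O(\gamma)$ of an orthogonal projection commuting with $YY^{\mathsf T}$.

Such projections are the critical points of $Q\mapsto\operatorname{tr}(QYY^{\mathsf T})$ on the Grassmannian, and this function has finitely many critical values. Near $W^*$ it follows that
$$|Z-Y|^2=|Z-QY|^2+|Y|^2-\operatorname{tr}(QYY^{\mathsf T})=2L(W^*)+O(\gamma^2).$$
Insert the three estimates into (17). The term $-\frac12|D|^2$ absorbs the errors involving $D$, which proves (16).

*Local minima.* Suppose that $W^*$ is a local minimum. Varying $g$ shows that $\Phi^*$ locally minimizes the distance to $Y$ among rank $r$ matrices. So it retains $r$ terms of a singular value decomposition of $Y$. These have the largest singular values, since otherwise rotating towards a discarded term would lower the loss. If $r=\min d_j$ or $\Phi^*=Y$, the minimum is global.

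Otherwise the intervals different from $[0,N]$ cover $\{0,\dots,N\}$, and a minimal subcover is a path. Hence $S(y)$ can be any small multiple, of either sign, of a fixed rank one normal matrix $E$. Since $\Phi^*-Y$ is a nonzero normal vector, there is $g$ arbitrarily close to $1$ that fixes $\Phi^*$ and satisfies $\langle\Phi^*-Y,g_NEg_0^{-1}\rangle\ne0$. This gives nearby points of smaller loss, a contradiction. ∎

**Exponential convergence.** By Theorem B, almost every trajectory satisfies $t\lambda_-\to0$. Consider a nonconstant such trajectory, with limit $W^*$, and put $\mathcal E=L-L(W^*)$. The function $|\nabla L|$ is integrable and eventually monotone, so $t|\nabla L|\to0$.

Łojasiewicz's inequality gives $\varrho=O(t^{-\beta})$ for some $\beta>0$. By Corollary 5, $\lim t\dot\varrho/\varrho\le-\beta$, so $\varrho(2t)\le2^{-\beta/2}\varrho(t)$ for large $t$. By Cauchy–Schwarz,
$$(\varrho(t)-\varrho(2t))^2\le t\int_t^{2t}|\nabla L|^2\le t\,\mathcal E(t).$$
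Thus $\varrho^2\le Ct\mathcal E$, and (16) gives $\mathcal E\le C|\nabla L|^2+o(\mathcal E)$. Hence $\dot{\mathcal E}\le-c\,\mathcal E$ for large $t$. Both $\mathcal E$ and $\varrho$ decay exponentially. Also, $\nabla^2L(W^*)$ is positive semidefinite.

**The limit is almost surely a minimum.** Let $n$ be the number of weights. Let $Z_k$ be the semialgebraic set of critical points that are not local minima and have positive semidefinite Hessian of rank $k$. We claim that $\dim Z_k<n-k$.

Near $z\in Z_k$, minimize $L$ locally on the slices parallel to the image of $\nabla^2L(z)$. The minimizers form a connected analytic manifold of dimension $n-k$ containing all nearby critical points. If $Z_k$ had dimension $n-k$ at $z$, analyticity would make $L$ constant on this manifold. Then $z$ would be a local minimum. This proves the claim.

Stratify $Z_k$ into smooth manifolds. A trajectory converging exponentially to $z\in Z_k$ eventually lies in the $k$-dimensional local strong stable manifold of $z$. Along a stratum, these manifolds depend in a $C^1$ way on $z$, by the stable manifold theorem with parameters [23].

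Since $\dim Z_k+k<n$, their union is null, and so are its preimages under the flow at integer times. Thus almost every trajectory converges exponentially to a local minimum, which is global by Lemma 6. ∎
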